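\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\sa}{\mathsf a}
\newcommand{\sd}{\mathsf d}
\newcommand{\sm}{\mathsf m}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\diag}{diag}

\title[Transcendence of Mathieu eigenvalues]{Transcendence of Mathieu eigenvalues, with an application to the H\"ormander--Bernhardsson extremal function}
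\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Mathieu's equation
\[
y''+(a-2q\cos2x)y=0
\]
cannot have a rational characteristic exponent when $a$ and $q\ne0$ are algebraic. In particular, all the characteristic values $a_n(q)$, $b_n(q)$ are transcendental at every nonzero algebraic $q$.

The proof deforms the equation along the third Painlev\'e flow of type $D_8$ and estimates an interpolation determinant built from minors of the tau function. It shows that a nonalgebraic solution with rational monodromy exponent passes through no algebraic point.

It follows that the operators $L_{a,b}$ of Bondarenko, Ortega-Cerd\`a, Radchenko, and Seip have only transcendental eigenvalues when $ab\neq0$ is algebraic. For the constants $C$ and $L_\tau(1)$ of the H\"ormander--Bernhardsson function, at least two of the numbers $C/\pi$, $L_\tau(1)/C$, $L_\tau(1)/\pi$ are transcendental.
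\end{abstract}

\maketitle

\section{Introduction}

Among the entire functions of exponential type at most $\pi$ that equal $1$ at the origin, exactly one has least $L^1$ norm on the real line. This is the function $\varphi$ of H\"ormander and Bernhardsson \cite{HB}. Its zeros $\pm\tau_n$ are real, and two constants are attached to it:
\[
C=\frac1{\|\varphi\|_1}=0.5409\ldots,\qquad
L_\tau(1)=\sum_{n\ge1}\frac{(-1)^n}{\tau_n}=-0.4519\ldots.
\]
Bondarenko, Ortega-Cerd\`a, Radchenko, and Seip \cite{BOCRS} related them to the operators
\[
L_{a,b}f=z^2f''+(2z-a)f'+b^2z^2f .
\]
Call $\lambda$ an eigenvalue if $L_{a,b}f=\lambda f$ has a nonzero entire solution. By \cite[Theorem~1.1]{BOCRS}, $\varphi(z)=\Phi(z)\Phi(-z)$ for an eigenfunction $\Phi$ with
\begin{equation}\label{eq:HB}
a=\frac1{2C},\qquad b=\frac\pi2,\qquad \lambda=-\frac{L_\tau(1)}{2C}.
\end{equation}
Littmann \cite{Lit} has since expressed both constants through the first singularity of a Painlev\'e transcendent.

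The integrality conjecture of \cite{BOCRS} for the Taylor coefficients of $f(z)f(-z)$ was proved by Nguyen-Dang \cite{ND} and, independently, by F\"urnsinn, Radchenko, and Zudilin \cite{FRZ}. Nguyen-Dang deduced that one of $(\pi/4C)^2$ and $L_\tau(1)/2C$ is irrational. This is the only result we know on the arithmetic nature of the constants. His argument produces a sequence of integers tending to zero. It does not carry over to a general number field, because the conjugates of an eigenvalue need not be eigenvalues.

Our first result replaces irrationality by transcendence, for the whole spectrum.

\begin{theorem}\label{thm:HB}
If $ab$ is a nonzero algebraic number, then every eigenvalue of $L_{a,b}$ is transcendental. Consequently, at least two of the three numbers
\[
\frac C\pi,\qquad \frac{L_\tau(1)}{C},\qquad \frac{L_\tau(1)}{\pi}
\]
are transcendental.
\end{theorem}

This is one case of a theorem on Mathieu's equation
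\begin{equation}\label{eq:Mathieu}
y''+(a-2q\cos2x)y=0 .
\end{equation}
Recall that $\nu$ is a characteristic exponent if some nonzero solution satisfies $y(x+\pi)=e^{i\pi\nu}y(x)$. The characteristic values $a_n(q)$, $b_n(q)$ are the values of $a$ for which $\nu$ is an integer \cite[\S28.2]{DLMF}. Theorem~\ref{thm:HB} corresponds to $\nu=1/2$.

\begin{theorem}\label{thm:Mathieu}
If $a$ and $q\ne0$ are algebraic, then \eqref{eq:Mathieu} has no rational characteristic exponent. In particular, every characteristic value $a_n(q)$, $b_n(q)$ is transcendental when $q\ne0$ is algebraic.
\end{theorem}

We are not aware of an earlier transcendence result for these numbers. The solutions of \eqref{eq:Mathieu} are not known to reduce to $E$-functions, so Siegel's theory \cite{Sie} is not available. Theorems of Schneider--Lang type, such as those of \cite{Gas,Her}, need a number of algebraic points that grows with the degree of the field.

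Both results come from Theorem~\ref{thm:main} below, on algebraic points of solutions of the third Painlev\'e equation. That theorem also gives a nonlinear analogue of Siegel's theorem on the logarithmic derivative of the Bessel function (Corollary~\ref{cor:sinh}): if $v$ is a nonconstant solution of $v''+v'/r=\sinh v$ regular at $0$, then $e^{v(r)}$ and $v'(r)$ are not both algebraic at an algebraic $r\ne0$.

\subsection*{Method of proof}
Mathieu's equation is a member of an isomonodromic family governed by Painlev\'e~III of type $D_8$. This link is well known; see \cite{BGG}. An algebraic pair $(a,q)$ thus gives an algebraic point $x_0$ of a threefold with an algebraic vector field. Differentiating along and across the flow yields many linear forms with algebraic coefficients.

When $\nu$ is rational, the expansion of the tau function at time $t=0$ gives a second family of linear forms, with rational coefficients. At one archimedean place, the forms of the first family are very close to the span of the second. We put both families into one determinant. For the gain at this single place to outweigh the losses at all the others, the second family must cost nothing to leading order. This is the main point. With a large parameter $n$, the relevant radius is $n^2$ at infinity, about $p^{-2/(p-1)}$ at the primes $p=O(n)$, and $1$ at the remaining primes. By Mertens' estimate, the product of these radii stays bounded above and below. A basis of Pl\"ucker minors achieves this balance at all places at once.

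Several tools are borrowed. The Fredholm determinant for the tau function is that of Gavrylenko and Lisovyy \cite{GL}, in the form of a Widom constant \cite{CGL}; we rederive it so as to include the logarithmic case. The minors are Pl\"ucker coordinates in the sense of Sato and of Segal and Wilson \cite{SW}. Interpolation determinants are due to Laurent \cite{Lau}. Weighted jets along a transcendental curve, with a truncation of the curve that removes large primes from denominators, are used with such determinants in \cite{OAI}, and we have taken this device from there. The zero estimate follows the general pattern of \cite{Phi}, and the interpolation step uses the B\'ezoutian as in \cite{SS,CP}.

\subsection*{Organization of the paper}
Section~\ref{sec:flow} states the Painlev\'e theorem and proves a zero estimate. Section~\ref{sec:tau} constructs the tau function and the minors, and Section~\ref{sec:est} estimates them. Section~\ref{sec:proof} proves the Painlev\'e theorem. Theorems~\ref{thm:HB} and~\ref{thm:Mathieu} are deduced in Section~\ref{sec:app}.

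\section{The Painlev\'e flow and a zero estimate}\label{sec:flow}

\subsection{The phase space}
Let $S$ be the smooth affine surface $w^2=4u(hu-1)$. Put
\[
\cA=\Q[S][t],\qquad U=\{t\ne0\}\times S,
\]
and define a derivation $\theta$ of $\cA$ by
\begin{equation}\label{eq:flow}
\theta t=t,\qquad \theta h=-tw,\qquad \theta u=w,\qquad \theta w=4hu-2-2tu^2 .
\end{equation}
Where $u\neq0$, put $\kappa=w/2u$. Then $h=\kappa^2+1/u$, $\theta u=2\kappa u$ and $\theta\kappa=1/u-tu$. So the integral curves are the solutions of
\begin{equation}\label{eq:PIII}
\Bigl(t\frac d{dt}\Bigr)^2\log u=\frac2u-2tu,
\end{equation}
the third Painlev\'e equation of type $D_8$. The involution
\[
t^*=t,\qquad u^*=1/(tu),\qquad \kappa^*=-\kappa-\tfrac12
\]
commutes with $\theta$. Use it to glue $U$ to a second copy $U^*$, with coordinates $t,h^*,u^*,w^*$. The result is a smooth threefold $X$ over $\Q$ to which $\theta$ and $*$ extend. Let
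\[
\Theta=X\setminus U=\{u^*=0\}.
\]
Along this irreducible divisor $w^*$ has a simple zero, $u^*$ a double zero, and $\kappa^*$ a simple pole. The flow is transverse to $\Theta$, since $\theta w^*=-2$ there.

To a point of $U$ we attach the linear system
\begin{equation}\label{eq:lin}
z\frac{dY}{dz}=BY,\qquad B=A+zE+\frac tzN,
\end{equation}
where
\[
A=\begin{pmatrix}0&1\\h&0\end{pmatrix},\qquad
E=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad
N=\begin{pmatrix}-w/2&u\\1-hu&w/2\end{pmatrix}.
\]
The matrices $N$ that occur are exactly the nilpotent ones with $\tr AN=1$. Let $\partial$ be a derivation with $\partial t=t$, and let $\Omega=cE-(t/z)N$. Comparing powers of $z$ gives
\begin{equation}\label{eq:Lax}
\partial B=z\frac{d\Omega}{dz}+[\Omega,B]
\iff c=-tu\ \text{ and $\partial$ acts by \eqref{eq:flow}.}
\end{equation}
Hence the trace $\gamma$ of the monodromy of \eqref{eq:lin} around $z=0$ is constant on integral curves. For $u\ne0$,
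\begin{equation}\label{eq:gauge}
(1+\kappa E)^{-1}B(1+\kappa E)=\begin{pmatrix}\kappa&1+tu/z\\z+1/u&-\kappa\end{pmatrix},
\end{equation}
and the substitution $(Y_1,Y_2)\mapsto(z^{-1/2}Y_2,z^{1/2}Y_1)$ turns this system into the starred one. So $\gamma$ extends holomorphically to $X$, with $\gamma(x^*)=-\gamma(x)$.

The only algebraic integral curve is
\[
\mathcal E=\{tu^2=1,\ w=-u/2\}.
\]
Indeed, for an algebraic solution the left side of \eqref{eq:PIII} tends to $0$ as $t\to\infty$. Thus $u=t^{-1/2}e^v$ for one branch of the root, where $v$ is a Puiseux series tending to $0$. The equation becomes $\theta^2v=-4t^{1/2}\sinh v$, and leading terms show that $v=0$.

\begin{theorem}\label{thm:main}
Let $x_0\in X(\overline\Q)$. If $\gamma(x_0)=2\cos\pi\nu$ with $\nu\in\Q$, then $x_0\in\mathcal E$.
\end{theorem}

\subsection{Functions with a simple pole}
Put
\[
H=h+tu,\qquad \nabla=\theta+H,\qquad P_j=\nabla^j1\in\cA .
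\]
Note that $\theta H=tu$. From $H=H^*+\kappa^*+\frac14$ and $\theta\kappa^*+\kappa^{*2}=h^*-tu^*$ we get, by induction,
\begin{equation}\label{eq:Pstar}
P_j\in\Q[t,h^*,u^*,w^*]+\kappa^*\,\Q[t,h^*,u^*,w^*].
\end{equation}
So the $P_j$ are sections of $\mathcal O(\Theta)$. Zeros of their linear combinations will always mean zeros as sections. The sections $P_0=1$ and $P_1=H$ have no common zero.

Fix a nonzero value of $t$ in a field $\mathbb F$ of characteristic $0$. The function field of $S$ is generated by $\xi=h^*$ and $y=\kappa^*$, with
\[
tu=\xi-y^2,\qquad tw=-(1+2y)(\xi-y^2),\qquad H=\xi+y+\frac14+\frac t{\xi-y^2}.
\]
The \emph{degree} of $f\in\mathbb F[S]$ is its total degree as a rational function of $\xi,y$, and its \emph{top form} is its leading homogeneous part. Its \emph{level} is its order of pole along $\Theta$, which is its degree in $y$. Since the denominator of $f$ is a power of $\xi-y^2$, the $y$-degree of the top form is at most the level.

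\begin{lemma}\label{lem:level}
\begin{enumerate}[label=\textup{(\roman*)}]
\item The functions of level $\le\ell$ and degree $\le J$ form a space of dimension at most $\ell J+1$.
\item For $\ell=1$ this space has the basis $P_0,\dots,P_J$, and $\deg P_j=j$.
\item Let $\mathbb F=\CC$. Two linearly independent functions of level $\le1$ have only finitely many common zeros on the fibre of $X$ over $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The monomials $H^iu^jw^e$ with $e\in\{0,1\}$ span $\mathbb F[S]$. Their top forms are nonzero multiples of $(\xi+y)^iy^{2j+3e}$, which are linearly independent. So every top form of degree $j\ge1$ is a polynomial congruent to a multiple of $\xi^j+j\xi^{j-1}y$ modulo $y^2$. Those of $y$-degree $\le\ell$ span at most $\ell$ dimensions, which proves (i).

On top forms $\nabla$ acts as $\xi+y-y^2\partial_y$. Hence $P_j$ has top form $\xi^{j-1}(\xi+jy)$, and (ii) follows from (i).

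For (iii), we show that the sections vanishing on an irreducible curve $\Gamma$ span at most one dimension. If $\Gamma\subset\Theta$, they are constants by (i). Suppose $\Gamma$ meets $S$. The ring $\CC[S][1/u]=\CC[u^{\pm1},w]$ is factorial, and the divisor of $u$ is twice a prime divisor. So $2\Gamma$ is the divisor on $S$ of some $f\in\CC[S]$. If $F$ has level $1$ and degree $j$ and vanishes on $\Gamma$, then $f$ divides $F^2$. Thus the top form of $f$ divides $\xi^{2j-2}(\xi+jy)^2$. It is not a multiple of a power of $\xi$ alone, by the first paragraph. So $f$ determines $j$. A space whose nonzero elements all have level $1$ and the same degree has dimension at most one, by (ii).
\end{proof}

\subsection{The zero estimate}
Define
\[
V_D=\operatorname{span}_\Q\{t^iP_j:2i+j\le D\}.
\]
Then $\dim V_D\ge D^2/4$ and $\nabla V_D\subset V_{D+1}$.

\begin{proposition}\label{prop:zero}
Let $0\ne F\in V_D$. The sections $\nabla^kF$, $0\le k\le2D+3$, do not all vanish on any irreducible curve of $X$ other than $\mathcal E$.
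\end{proposition}

\begin{proof}
Write $F=\sum_{j\le J}c_j(t)P_j$ with $c_J\ne0$, and suppose that they all vanish on $\Gamma\ne\mathcal E$.

Assume first that $\Gamma$ lies in a fibre $t=t_1$. Let $\mathcal D=\sum c_j(t)(t\partial_t)^j$. The coefficients of $\nabla^kF$ in the $P_j$ are those of $(t\partial_t)^k\mathcal D$ in the powers of $t\partial_t$. By Lemma~\ref{lem:level}, the linear forms $g\mapsto((t\partial_t)^k\mathcal Dg)(t_1)$, $k\le2D+3$, are therefore proportional. But
\[
\mathcal D(t-t_1)^i=I(i)(t-t_1)^{i+e}+\text{higher terms},
\]
where $e\le D$ and the indicial polynomial $I$ is nonzero of degree $\le D$. Two values $0\le i\le D+1$ have $I(i)\ne0$. They give distinct orders of vanishing $\le2D+1$, a contradiction.

Now assume that $t$ is not constant on $\Gamma$. Choose a general point $x_1\in\Gamma$, over $t_1$. There $c_J(t_1)\ne0$, and $\Gamma$ is smooth, transverse to the fibre, and not tangent to $\theta$. Choose local coordinates $s=\log(t/t_1)$, $s_1$, $s_2$ with $\theta=\partial_s$ and $\Gamma=\{s_1=s,\ s_2=0\}$. Trivialize $\mathcal O(\Theta)$ so that $\nabla=\partial_s$. Then $F(s,s_1,0)$ is divisible by $(s-s_1)^{2D+4}$. On the fibre $s=0$, both $F$ and $\nabla F$ thus lie in the ideal $(s_2,s_1^{r})$, where $r=2D+3$. They have different degrees, so $x_1$ is an isolated common zero by Lemma~\ref{lem:level}. Its multiplicity is at least $r$.

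Take $P\in\{P_0,P_1\}$ nonzero at $x_1$. The map $(F/P,\nabla F/P)$ on the fibre has local degree $\ge r$ at $x_1$, hence degree $\ge r$. Choose $g_1,\dots,g_r\in\CC[S]$ linearly independent over $\CC(F/P,\nabla F/P)$. The functions
\[
g_iF^{a}(\nabla F)^bP^{m-a-b}\qquad(a+b\le m)
\]
are linearly independent. They have level $\le m+O(1)$ and degree $\le m(D+1)+O(1)$. As $m\to\infty$, Lemma~\ref{lem:level}(i) gives $r/2\le D+1$, which is false.
\end{proof}

\section{The tau function and its minors}\label{sec:tau}

\subsection{Gluing two Bessel systems}
The matrices of determinant $-1$ that anticommute with $A$ are
\[
R=\begin{pmatrix}\alpha&-\beta\\h\beta&-\alpha\end{pmatrix},\qquad \alpha^2-h\beta^2=1 .
\]
They form an unramified double cover of $S$, through $u=-\beta^2$ and $w=-2\alpha\beta$. We have $R^2=1$ and $RER=-N$. So $Y(z)\mapsto RY(t/z)$ is a symmetry of \eqref{eq:lin}. Conjugation by $R$ has coefficients in $\Z[\frac12][h,u,w]$, of degree at most $1$ in $(u,w)$.

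Let $\bar x=(\bar h,\bar u,\bar w)\in S(\CC)$ with $|\bar h|<1/4$. Bars will denote objects attached to this point. Put
\[
b_k(\sigma)=\frac1{k!\,(1+2\sigma)_k},
\]
and let $J(z)=\sum_{k\ge0}J_kz^k$, where $J_k$ has the rows $(1,0)b_k(\bar A)$ and $(1,0)(k+\bar A)b_k(\bar A)$. Then $J$ is entire, $J(0)=1$ and $\det J=1$. Set
\[
J_+(z)=J(z),\qquad J_-(z)=\bar RJ(t/z)\bar R .
\]
The matrices $J_\pm z^{\bar A}$ solve the Bessel systems with coefficients $\bar A+zE$ and $\bar A+(t/z)\bar N$, respectively. The vector field
\[
\bar\theta=t\partial_t+\bar w\partial_{\bar u}+(4\bar h\bar u-2)\partial_{\bar w}
\]
lifts to $\bar\theta\bar R=\bar A\bar R$, and consequently
\begin{equation}\label{eq:thetaJ}
\bar\theta J_+=0,\qquad \bar\theta J_-=-\frac tz\bar NJ_- .
\end{equation}

Let $\cH=\cH_+\oplus\cH_-$ be the space of $L^2$ row vectors of length two on the unit circle, split into nonnegative and negative powers of $z$. Let $\Pi_\pm$ be the projections. The subspaces $\cH_-J_+$ and $\cH_+J_-$ are the graphs of the operators
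\[
\sa\chi=\Pi_+\bigl(\Pi_-(\chi J_+^{-1})J_+\bigr)\quad(\chi\in\cH_-),\qquad
\sd\phi=\Pi_-\bigl(\Pi_+(\phi J_-^{-1})J_-\bigr)\quad(\phi\in\cH_+).
\]
Their $2\times2$ blocks linking $z^i$ and $z^{-j}$, for $i\ge0$ and $j\ge1$, are
\begin{equation}\label{eq:blocks}
\sum_{k<j}(J^{-1})_kJ_{i+j-k}
\qquad\text{and}\qquad
t^{i+j}\sum_{k\le i}\bar R(J^{-1})_kJ_{i+j-k}\bar R .
\end{equation}
Both operators are of trace class. The tau function
\[
\cT(t,\bar x)=\det(1-\sd\sa)=\sum_{s\ge0}\cT_s(\bar x)t^s
\]
is holomorphic, entire in $t$, and $\cT_0=1$. Expand it as a sum of products of a minor of $\sd$ and a minor of $\sa$. A minor of $\sd$ of size $k$ has degree $\le k$ in $(\bar u,\bar w)$ and carries a power $t^s$ with $s\ge k^2/2$. Therefore
\begin{equation}\label{eq:Ts}
\cT_s\in\Z\Bigl[\tfrac12,\ \bar h,\ \tfrac1{i(i^2-4\bar h)}\ (1\le i\le s)\Bigr][\bar u,\bar w],
\qquad \deg_{\bar u,\bar w}\cT_s\le\sqrt{2s}.
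\end{equation}

\begin{proposition}\label{prop:glue}
We have $\cT(t,\bar x)\ne0$ if and only if there is a factorization
\[
\Psi_-J_+=\Psi_+J_-,\qquad \det\Psi_\pm=1,
\]
with $\Psi_\pm$ entire in $z^{\pm1}$. In that case there is a unique one for which $\Psi_-(\infty)\in1+\CC E$ and $Y=\Psi_-J_+z^{\bar A}$ solves a system of the form \eqref{eq:lin}, with $N=\Psi_+(0)\bar N\Psi_+(0)^{-1}$. The resulting holomorphic map
\[
\Xi:(t,\bar x)\longmapsto(t,h,u,w)
\]
is the identity at $t=0$, carries $\bar\theta$ to $\theta$, and satisfies
\begin{equation}\label{eq:logder}
H\circ\Xi=\bar h+\bar\theta\log\cT .
\end{equation}
\end{proposition}

\begin{proof}
A factorization gives $\cH_-J_+\cap\cH_+J_-=0$, so $1-\sd\sa$ is injective and $\cT\neq0$. Conversely, let $\cT\ne0$. For $\phi\in\cH_+$ there is a unique $\mathsf g\phi\in\cH_-$ with $(\phi+\mathsf g\phi)J_+\in\cH_+J_-$, namely
\begin{equation}\label{eq:g}
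\mathsf g\phi=\Pi_-(\chi J_+^{-1}),\qquad \chi=(1-\sd\sa)^{-1}\sd(\phi J_+).
\end{equation}
For $\phi=(1,0)$ and $(0,1)$, the vectors $\phi+\mathsf g\phi$ are the rows of a matrix $\Psi_-$ in a factorization on the circle. Both factors continue analytically, and their determinants are $1$ by Liouville's theorem. The factorization is unique up to a constant factor on the left.

With $\Psi_-(\infty)\in1+\CC E$, the two expressions for $Y$ show that
\[
B:=zY'Y^{-1}=B_0+zE+(t/z)N,
\]
where $B_0$ is traceless with upper right entry $1$. Exactly one choice of $\Psi_-(\infty)$ makes the diagonal of $B_0$ vanish; this defines $h$, with $B_0=A$. Put $\Psi_1=\Psi_+(0)^{-1}\Psi_+'(0)$. Near $0$, the matrix $B$ is conjugate to $(t/z)\bar N+\bar A+z\Psi_1+O(z^2)$. Comparing the two expansions of $\frac12\tr B^2$ gives
\begin{equation}\label{eq:trace}
\tr AN=1,\qquad H=\bar h+t\tr\bar N\Psi_1 .
\end{equation}
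So $\Xi$ is defined. At $t=0$ we have $\Psi_-=1$ and $\Psi_+=J$, so $\Xi$ is the identity. By \eqref{eq:thetaJ} and Liouville's theorem, $(\bar\theta Y)Y^{-1}$ has the form $cE-(t/z)N$. By \eqref{eq:Lax}, $\Xi$ carries $\bar\theta$ to $\theta$.

For $\phi\in\cH_+$ write $\phi+\sd\phi=\hat\phi J_-$ with $\hat\phi\in\cH_+$. Differentiate this, using \eqref{eq:thetaJ} and $\cH_-\cap\cH_+J_-=0$. We find
\[
(\bar\theta\sd)\phi=\mathsf j(\hat\phi(0)),\qquad\text{where }\ \mathsf j(e)=-\frac tz\,e\bar NJ_- .
\]
Hence $-\bar\theta\log\cT$ is the trace of the endomorphism $e\mapsto\hat\phi(0)$ of $\CC^2$, where $\phi=\sa\chi$ and $\chi=(1-\sd\sa)^{-1}\mathsf j(e)$. Now
\[
\Bigl(\hat\phi-\frac tze\bar N\Bigr)J_-=\chi+\sa\chi\in\cH_-J_+ .
\]
So $(\hat\phi-\frac tze\bar N)\Psi_+^{-1}$ lies in $\cH_-$, and must equal its polar part $-\frac tze\bar N\Psi_+(0)^{-1}$. This gives $\hat\phi(0)=-te\bar N\Psi_1$, and \eqref{eq:logder} follows from \eqref{eq:trace}.
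\end{proof}

\subsection{A local inverse}
For a point $x_0\in X(\CC)$, put $\omega=1$ if $x_0\in U$ and $\omega=u^*$ if $x_0\in\Theta$.

\begin{lemma}\label{lem:inverse}
Suppose that $\gamma(x_0)=2\cos2\pi\sigma_0$ with $|\sigma_0|<1/2$. Near $x_0$ there is a holomorphic map $\iota=(t,\bar x)$ such that $(\cT\circ\iota)^2/\omega$ is a unit, $\Xi\circ\iota$ is the identity off $\Theta$, and $\bar h=\sigma_0^2$ on the integral curve through $x_0$.
\end{lemma}

\begin{proof}
The equation $2\cos2\pi\sqrt{\bar h}=\gamma$ defines $\bar h$ holomorphically near $x_0$, with value $\sigma_0^2$ on the integral curve.

Let $x_0\in U$ and $\zeta=\sqrt z$. By the classical asymptotic theory \cite{Was}, the system \eqref{eq:lin} has a unique solution $Y_0$ with
\[
Y_0=e^{-2\zeta}\zeta^{-1/2}\begin{pmatrix}1+O(1/\zeta)\\-\zeta+O(1)\end{pmatrix}
\qquad(\zeta\to\infty,\ |\arg\zeta|\le\pi),
\]
and $Y_0$ is holomorphic in the parameters. Put $Y_k(z)=Y_0(e^{2\pi ik}z)$. The Cayley--Hamilton theorem gives $Y_2=\gamma Y_1-Y_0$. The Bessel system $\bar A+zE$ has solutions $\bar Y_k$ with the same properties and the same $\gamma$. So $\Psi_-=(Y_0,Y_1)(\bar Y_0,\bar Y_1)^{-1}$ is single-valued. For $-2\pi\le\arg z\le0$ it equals $\diag(1,\zeta)(1+O(1/\zeta))\diag(1,\zeta)^{-1}$. Hence it is entire in $1/z$, with $\Psi_-(\infty)\in1+\CC E$.

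The matrix $Y=\Psi_-Jz^{\bar A}$ solves \eqref{eq:lin}. By the symmetry of that system,
\[
Y(z)=R\,\Psi_-(t/z)J(t/z)z^{-\bar A}\bar R
\]
for a matrix $\bar R$ of determinant $-1$, independent of $z$. Comparing monodromies gives $\bar Re^{2\pi i\bar A}\bar R^{-1}=e^{-2\pi i\bar A}$. Taking principal logarithms, we see that $\bar R$ anticommutes with $\bar A$. So $\bar R$ defines a point $\bar x$, and $\Psi_-J_+=\Psi_+J_-$ with $\Psi_+=R\Psi_-(t/z)\bar R$. Proposition~\ref{prop:glue} finishes this case.

If $x_0\in\Theta$, make the construction on the fibre through a nearby point of the same integral curve. Extend $\iota$ to a flow box containing $x_0$ by means of the flow of $\bar\theta$, which is complete. By \eqref{eq:logder},
\[
\theta\log\bigl((\cT\circ\iota)^2/u^*\bigr)=2H^*+\tfrac12-2\bar h
\]
is holomorphic. The assertions follow by analytic continuation.
\end{proof}

\subsection{A basis of minors}
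The system \eqref{eq:lin} has a unique formal solution $e^{2\zeta}\zeta^{-1/2}\mathbf f$ with
\[
\mathbf f=\Bigl(\sum_{k\ge0}f_k\zeta^{-k},\ \sum_{k\ge0}g_k\zeta^{1-k}\Bigr)^{\mathsf T},\qquad f_0=g_0=1 .
\]
Its coefficients are determined by
\begin{equation}\label{eq:rec}
\begin{aligned}
f_k-g_k&=\tfrac{2k-1}4f_{k-1}+tu\,g_{k-2}-\tfrac{tw}2f_{k-3},\\
\tfrac{2k+1}4f_k+\tfrac{2k-1}4g_k&=-hf_{k-1}-tu\,g_{k-1}+\tfrac{tw}2(f_{k-2}-g_{k-2})-t(1-hu)f_{k-3}.
\end{aligned}
\end{equation}
So $16^kk!f_k$ and $16^kk!g_k$ are integer polynomials of degree $\le2k$, with coefficients $e^{O(k\log(k+1))}$. For the Bessel system $\bar A+zE$ we write $\bar{\mathbf f}$. With $\sigma^2=\bar h$,
\begin{equation}\label{eq:fbar}
\bar f_k=\frac{(\frac12+2\sigma)_k(\frac12-2\sigma)_k}{4^kk!},\qquad
\bar g_k=\bar f_k-\frac{2k-1}4\bar f_{k-1}.
\end{equation}

Let $n$ be even, and put $\phi_{2i}=(z^i,0)$, $\phi_{2i+1}=(0,z^i)$. For each $0\le j\le n^2$, choose a partition $n\ge\mu_0\ge\dots\ge\mu_{n-1}\ge0$ of $j$, and set
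\[
\varpi_j=\det\bigl([\zeta^{\,b-\mu_b}]\,\phi_a\mathbf f\bigr)_{0\le a,b<n}\in\cA,
\]
where $[\zeta^r]$ extracts a coefficient. The $(a,b)$ entry is $f_k$ or $g_k$ with $k=a-b+\mu_b<2n$, and is zero if $k<0$. In each term of the determinant the indices add up to $j$. Hence:
\begin{equation}\label{eq:size}
\parbox{0.82\textwidth}{$\varpi_j$ is $p$-integral for $p>2n$, and $16^jj!\,\varpi_j$ is an integer polynomial of degree $\le2j$ with coefficients $e^{O((j+n)\log n)}$.}
\end{equation}

Define linear forms $\ell_b(\phi)=[\zeta^{\,b-\mu_b}]\,\phi\bar{\mathbf f}$, and maps
\[
\sm_0=(\ell_b(\phi_a))_{b,a},\qquad
\sm_1\chi=\bigl(\ell_b(\Pi_-(\chi J_+^{-1}))\bigr)_b,\qquad
\sm_2(c_a)=\sum_{a<n}c_a\phi_aJ_+ .
\]

\begin{proposition}\label{prop:basis}
We have
\begin{equation}\label{eq:bordered}
\cT\cdot(\varpi_j\circ\Xi)=\det\begin{pmatrix}1-\sd\sa&-\sd\sm_2\\ \sm_1&\sm_0\end{pmatrix}.
\end{equation}
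For $D\le n^2$, the functions $t^i\varpi_j$ with $2i+j\le D$ form a basis of $V_D$.
\end{proposition}

\begin{proof}
Uniqueness of the formal solution gives $\mathbf f\circ\Xi=\Psi_-\bar{\mathbf f}$. Moreover $\phi_a\Psi_-=(1+\mathsf g)\Pi_+(\phi_a\Psi_-)$, and $\Pi_+(\phi_a\Psi_-)-\phi_a$ is a combination of $\phi_0,\dots,\phi_{a-1}$. So by \eqref{eq:g},
\[
\varpi_j\circ\Xi=\det\bigl(\ell_b(\phi_a+\mathsf g\phi_a)\bigr)
=\det\bigl(\sm_0+\sm_1(1-\sd\sa)^{-1}\sd\sm_2\bigr),
\]
and \eqref{eq:bordered} is the Schur complement formula.

The right side of \eqref{eq:bordered} is holomorphic. Lemma~\ref{lem:inverse} applies at points of $\Theta$ with $h^*=1/16$ and small $t$, where $\gamma$ is close to $0$. So $\varpi_j$ has at most a simple pole along $\Theta$. By Lemma~\ref{lem:level} over $\Q(t)$, it is a $\Q(t)$-combination of the $P_l$. The $P_l$ remain independent at every $t\in\CC$, including $t=0$, where $P_l=h^l$. So the coefficients are polynomials.

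Grade $\cA$ by giving $t,h,u,w$ the weights $2,1,-1,-\frac12$. Since $\theta$ raises weights by at most $\frac12$, the highest part of $t^iP_l$ is $t^iH^l$, of weight $2i+l$. These parts are linearly independent. By \eqref{eq:rec}, the highest part of both $f_k$ and $g_k$ is $(-H)^k/k!$. Thus the highest part of $\varpi_j$ is
\[
(-H)^j\det\bigl(1/(a-b+\mu_b)!\bigr).
\]
By Aitken's formula this determinant is $1/j!$ times the number of standard tableaux of shape $\mu$, so it is nonzero. Therefore $\varpi_j$ is a nonzero multiple of $P_j$ plus a combination of the $t^iP_l$ with $2i+l\le j$ and $l<j$. The change of basis is triangular.
\end{proof}

\section{Estimates at all places}\label{sec:est}

From here to the end of Section~\ref{sec:proof}, $x_0$ is a counterexample to Theorem~\ref{thm:main}. It is defined over a number field $\mathbb K\subset\CC$ and lies over $t=t_0$. Replacing it by $x_0^*$ if necessary, we may assume
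\[
\gamma(x_0)=2\cos2\pi\sigma_0,\qquad \sigma_0\in\Q\cap[0,\tfrac14].
\]
Let $d_0$ be the denominator of $\sigma_0$. We take a large integer $Q$ and then a multiple $n$ of $2Q^3$, sufficiently large in terms of $Q$. Put
\begin{equation}\label{eq:param}
D=n^2/Q^6,\qquad T=QD,\qquad V=V_{4D}.
\end{equation}
\emph{All implied constants depend on $x_0$ only}, and not on $Q$ or $n$.

A \emph{monomial of length $M$} is a product of $M$ of the basis elements $t^i\varpi_j$ of $V$. Let $V^M$ be their span. Since $1\in V$, these spaces increase with $M$. For $G\in V^M$ write
\[
\widetilde G=\cT^M\cdot(G\circ\Xi).
\]

\subsection{Expansion at \texorpdfstring{$t=0$}{t=0}}
Let $\delta=\bar h-\sigma_0^2$. Let $\cR$ be the completion of $\cA$, written in barred variables, at the ideal $(t,\delta)$. Its elements are the series
\[
\sum c_{s,j,e}\,t^s\delta^je,\qquad e\in\{\bar u^i,\ \bar u^i\bar w:i\ge0\},
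\]
with rational coefficients and finitely many $e$ for each $(s,j)$. Give such a term the weight $s+nj$, and let $\ord_0$ be the least weight that occurs. The conic $\delta=0$ in $S$ is geometrically integral, so $\ord_0$ is a valuation, also with complex coefficients.

Formula \eqref{eq:logder} and the identities $tu=\theta H$, $w=\theta u$, $h=H-tu$ express $\Xi$ in terms of $\cT\in\cR$. So $\Xi$ induces an automorphism $\Xi^*$ of $\cR$ that fixes $t$ and is the identity modulo $t$. We put $\ord_0G=\ord_0\Xi^*G$ and extend this to rational functions on $X$. Then $\ord_0t=1$ and $\ord_0u=0$. For $F\in V$,
\[
\cT\cdot\Xi^*(\nabla F)=(\bar\theta+\bar h)\widetilde F .
\]
So $\nabla$ does not decrease $\ord_0$ on $V$. With \eqref{eq:Ts} and the Cauchy--Schwarz inequality, the same identity shows that
\begin{equation}\label{eq:deg}
\deg_{\bar u,\bar w}\,[t^s]\widetilde G\le\sqrt{2Ms}\qquad(G\in V^M).
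\end{equation}

\subsection{Norms of the minors}
Let $\Sigma$ consist of $\infty$ and the primes $p\le4d_0n$. Call $\infty$ and the primes dividing $2d_0$ exceptional. Put $\varepsilon_v=1$ at the exceptional places and $\varepsilon_v=(\log n)/n$ at the other places of $\Sigma$. Define radii
\[
\rho_\infty=n^2,\quad \eta_\infty=\tfrac1{16},\qquad
\rho_p=p^{-2/(p-1)}e^{-\varepsilon_p},\quad \eta_p=n^{-10}.
\]
The estimates of Chebyshev and Mertens give, with sums over $\Sigma$,
\begin{equation}\label{eq:balance}
\begin{gathered}
\sum\log\rho_v=O(1),\qquad \sum\varepsilon_v=O(1),\\
\sum|\log\rho_v|=O(\log n),\qquad \sum|\log\eta_v|=O(n).
\end{gathered}
\end{equation}
Give $t,\delta,\bar u,\bar w$ the sizes $\rho_v^2,\eta_v,r_v,r_v^2$. Here $r_v$ is a large constant at the exceptional places and $1$ at the others. For an element of $\cR$, let $\|\cdot\|_\infty$ be the sum of the sizes of its terms. Let $\|\cdot\|_p$ be the largest $p$-adic size of a term with $s<n^4$. For large $r_v$ these are submultiplicative. We also require $r_\infty$ to exceed $|\bar u|$ and $|\bar w|$ at $\iota(x_0)$.

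\begin{proposition}\label{prop:norm}
For $v\in\Sigma$ and $j\le n^2$,
\[
\|\widetilde\varpi_j\|_v\le\rho_v^{j/2}e^{O(\varepsilon_vn^2)}.
\]
\end{proposition}

\begin{proof}
Drop the index $v$, and let $\Lambda$ stand for any quantity $e^{O(\varepsilon n)}$. This absorbs $\rho^{\pm1}$ and fixed powers of $n$. We claim that
\begin{equation}\label{eq:coef}
\|(J^{\pm1})_k\|\le\Lambda\rho^{-k}e^{-\varepsilon k},\qquad
\|\bar f_k\|,\ \|\bar g_k\|\le\Lambda\rho^{k/2}.
\end{equation}
The first bound is asserted for all $k$ at $\infty$ and for $k\le2n^4$ at $p$. The second is asserted for $k\le2n$.

Since $\det J=1$, it suffices to treat $J$. Since $\bar A^2=\bar h$, the entries of $b_k(\bar A)$ are obtained from the even and odd parts of $b_k(\sigma)$. By the Cauchy inequalities it is thus enough to bound $b_k(\sigma)$ and \eqref{eq:fbar} for $|\sigma^2-\sigma_0^2|\le\eta$, or on a slightly larger disc at $\infty$.

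At $\infty$ we have $|b_k|\le e^{O(k)}/k!^2$ and $|\bar f_k|\le e^{O(k)}k!$, which give \eqref{eq:coef}.

At $p$, the number $\sigma\in\CC_p$ is within $n^{-5}$ of $\pm\sigma_0$. So $|i+2\sigma|_p=|i\pm2\sigma_0|_p>n^{-5}$ for $1\le i\le2n^4$. Among $k$ consecutive such factors, at most $k/p^r+1$ have absolute value $\le p^{-r}$, and none does if $p^r\ge n^5$. Hence $|b_k|_p\le n^5p^{2k/(p-1)}$. If $p$ is exceptional, then $|\bar f_k|_p\le e^{O(k)}$, which suffices. If not, each Pochhammer symbol in \eqref{eq:fbar} has at least $\lfloor k/p^r\rfloor$ factors of absolute value $\le p^{-r}$, for every $r$. Hence
\[
|\bar f_k|_p\le|k!|_p\le n^{O(1)}p^{-k/(p-1)}.
\]
This proves \eqref{eq:coef}.

In \eqref{eq:bordered}, measure the entries in the basis $(z/\rho)^i(1,0)$, $(z/\rho)^i(0,1)$ of $\cH$. Also weight the border row $b$ by $\rho^{(b-\mu_b)/2}$ and the border column $a$ by $\rho^{-a/2}$. The determinant is thereby weighted by $\rho^{-j/2}$. By \eqref{eq:blocks} and \eqref{eq:coef}, the entries of $\sa$ and $\sd$ linking $z^i$ and $z^{-l}$ are now at most $\Lambda e^{-\varepsilon(i+l)/2}$. The entries of $\sm_0,\sm_1,\sm_2$ are at most $\Lambda$. At a prime we work modulo $t^{n^4}$, so only $i,l<n^4$ matter.

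After the identity is removed, a row indexed by $z^{-l}$ therefore has entries at most $\Lambda e^{-\varepsilon l/2}$. Expand the determinant in principal minors, each containing the border and $k$ further indices. The corresponding values of $l$ add up to at least $k^2/4$. At a prime the result is at most
\[
\max_k\Lambda^{k+n}e^{-\varepsilon k^2/8}=e^{O(\varepsilon n^2)}.
\]
At $\infty$ it is $O\bigl(\sum_k(k+n)!\,\Lambda^{k+n}e^{-k^2/16}\bigr)=e^{O(n^2)}$.
\end{proof}

For a monomial $G$ of length $M$, let $d(G)\le4DM$ be the sum of the numbers $2i+j/2$ over its factors $t^i\varpi_j$. For a suitable constant $c$,
\[
\|\widetilde G\|_v\le\cN_v(G):=\rho_v^{d(G)}e^{c\varepsilon_vMn^2}\qquad(v\in\Sigma).
\]
Put $\cN_v(G)=\rho_v=\eta_v=1$ for $v\notin\Sigma$. By \eqref{eq:balance},
\begin{equation}\label{eq:neutral}
\prod_v\cN_v(G)\le e^{O(Mn^2)},\qquad \prod_v\rho_v^{-2s}\eta_v^{-j}\le e^{O(s+nj)}.
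\end{equation}
The proof depends on the absence of a factor $\log n$ from these exponents.

\subsection{Linear forms at \texorpdfstring{$t=0$}{t=0}}
Write $c_{s,j,e}(G)$ for the coefficients of $\widetilde G$.

\begin{lemma}\label{lem:rows0}
Let $n\le Z_0\le n^4$, and let $W\subset V^M$ be spanned by some monomials. Among the forms $c_{s,j,e}$ on $W$ of weight $<Z_0$, one can choose a basis $\mathcal Z$ of their span such that
\[
|\mathcal Z|=O(M^{1/2}Z_0^{5/2}/n)
\]
and the following holds. At each place $v$, after a unipotent change of this basis depending on $v$, the value of the form indexed by $(s,j,e)$ on each of these monomials $G$ has absolute value at most $\rho_v^{-2s}\eta_v^{-j}\cN_v(G)$.
\end{lemma}

\begin{proof}
Choose $\mathcal Z$ greedily in order of increasing weight. The count follows from \eqref{eq:deg}. For $v\in\Sigma$ the bound holds with no change of basis.

Let $p\notin\Sigma$. By \eqref{eq:Ts}, $\cT$ is $p$-integral modulo $t^{n+2}$. So $\Xi^*$ and its inverse are $p$-integral modulo $t^{n+1}$. Let $\delta'$ be obtained from $(\Xi^*)^{-1}\delta$ by deleting the terms divisible by $t^{n+1}$. It is $p$-integral and congruent to $\delta$ modulo $t$. Regard $\cA$ as a subring of its completion, and expand
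\[
G=\sum c'_{s,j,e}(G)\,t^s\delta'^je .
\]
For a monomial $G$ the coefficients are $p$-integral, by \eqref{eq:size}. Since $\Xi^*\delta'=\delta+O(t^{n+1})$,
\[
\cT^M\,\Xi^*(t^s\delta'^je)=t^s\delta^je+\text{terms of higher weight}.
\]
So $c_{s,j,e}-c'_{s,j,e}$ vanishes wherever all the forms of lower weight vanish. On $W$ it is therefore a combination of members of $\mathcal Z$ of lower weight. Replace each member of $\mathcal Z$ by the corresponding $c'_{s,j,e}$.
\end{proof}

\subsection{Linear forms at \texorpdfstring{$x_0$}{x0}}
Let $\mathbf y=(y_1,\dots,y_4)$ be $(t,h,u,w)$ if $x_0\in U$, and $(t,h^*,u^*,w^*)$ otherwise. Choose local coordinates $s=\log(t/t_0)$, $s_1$, $s_2$ centred at $x_0$, with $\theta=\partial_s$. Give them the weights $1,n,n$, and let $\ord_1$ be the resulting valuation on meromorphic germs. Then $0\le\ord_1\omega\le2$ and $\ord_1H\ge-1$. So $\nabla$ lowers $\ord_1$ by at most $1$.

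Fix two vector fields $\partial_1,\partial_2$ on $S$, with integer polynomial coefficients in $y_2,y_3,y_4$, that are independent at $x_0$. On $V^M$ consider the forms
\[
\cL(G)=\bigl(\partial_1^{i}\partial_2^{j}\theta^k(\omega^MG)\bigr)(x_0),\qquad\text{of weight }k+n(i+j).
\]
Those of weight $<Z_1$ all vanish at $G$ exactly when $\ord_1(\omega^MG)\ge Z_1$.

\begin{lemma}\label{lem:rows1}
Let $M\le n^3$ and $2Z_1\le Z_0\le n^4$, and let $\cL$ have weight $<Z_1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The values of $\cL$ on the monomials of length $M$ lie in $\mathbb K$. Their conjugates and a common denominator are bounded by $n^{O(MD+Z_1)}$.
\item One can write $\cL=\cL'+\cL''$, where $\cL'$ is a complex linear combination of the $c_{s,j,e}$ of weight $<Z_0$, and on monomials
\[
|\cL''(G)|\le\cN_\infty(G)\,n^{-Z_0+O(M+Z_1)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:Pstar}, each $\omega t^i\varpi_j$ is a polynomial in $\mathbf y$. By \eqref{eq:size}, these polynomials have degree $O(D)$, and their coefficients and a common denominator are $n^{O(D)}$. To see this in the starred chart, note that $h,u,w$ are fixed polynomials in $\mathbf y$ divided by $tu^{*2}$. After reduction to degree $\le1$ in $w^*$, division by a power of $tu^{*2}$ is carried out term by term. Multiplying $M$ of these polynomials and applying fewer than $Z_1$ fixed derivations gives (i).

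For (ii), Lemma~\ref{lem:inverse} gives
\[
\omega^MG=(\omega/\cT\circ\iota)^M\,(\widetilde G\circ\iota)
\]
on a fixed neighbourhood of $x_0$, and the first factor is holomorphic. Split $\widetilde G$ into three parts. The terms of weight $<Z_0$ define $\cL'$. The other terms with $nj\ge Z_0/2$ contribute nothing, because $\ord_1(\delta\circ\iota)\ge n$. The remaining terms have $s>Z_0/2$. Since $\rho_\infty^2=n^4$ and $t$ is bounded, their sum is at most $\cN_\infty(G)n^{-Z_0}$ on the neighbourhood. Cauchy's estimates complete the proof.
\end{proof}

\section{Determinant proof of Theorem~\ref{thm:main}}\label{sec:proof}

There are three steps. We first find three sections that vanish to high order both at $t=0$ and at $x_0$, and have $x_0$ as an isolated common zero. From them we deduce that many of the forms at $x_0$ are independent of the forms at $t=0$. We then apply the product formula to the resulting determinant.

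\subsection{Three auxiliary sections}

\begin{lemma}\label{lem:aux}
There are $F_1,F_2,F_3\in V$ that have $x_0$ as an isolated common zero and satisfy $\ord_0F_i\ge T$ and $\ord_1F_i\ge D$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:rows0} with $W=V_D$, $M=1$ and $Z_0=T$. By \eqref{eq:param},
\[
|\mathcal Z|=O(T^{5/2}/n)=O(D^2/\sqrt Q)\le\tfrac12\dim V_D .
\]
Consider the matrix of these forms in the basis $t^i\varpi_j$. Let $\mathfrak H$ be the height of its vector of maximal minors, with the Euclidean norm at infinity. By \eqref{eq:balance} and \eqref{eq:neutral},
\[
\log\mathfrak H=O\bigl((n^2+D\log n)\dim V_D\bigr).
\]
The Bombieri--Vaaler form of Siegel's lemma \cite{BV} gives a nonzero integer vector in the kernel with entries at most $\mathfrak H^{1/(\dim V_D-|\mathcal Z|)}$. For large $n$ we have $n^2\le D\log n$. So there is $0\ne F\in V_D$ with $\ord_0F\ge T$ and with integer coordinates of size $n^{O(D)}$.

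Apply Lemma~\ref{lem:rows1} with $Z_1=4D$. Each $\cL(F)$ has absolute value at most $n^{-QD+O(D)}$, while its denominator and conjugates are $n^{O(D)}$. For large $Q$, taking the norm from $\mathbb K$ shows that $\cL(F)=0$. Thus $\ord_1F\ge4D-2$.

The sections $\nabla^kF$ with $k\le2D+3$ now lie in $V$ and have $\ord_0\ge T$ and $\ord_1\ge D$. By Proposition~\ref{prop:zero}, their common zero $x_0$ is isolated. Take three general rational linear combinations.
\end{proof}

\subsection{Interpolation}
Put $m=n^2$ and $Z_0=mT$.

\begin{proposition}\label{prop:interp}
There is an integer $M=O(m)$ such that the forms $\cL$ of weight less than $Z_1=2mD$ have rank at least $(mD)^3/6n^2$ on
\[
\{G\in V^M:\ord_0G\ge Z_0\}.
\]
\end{proposition}

\begin{proof}
We may use complex coefficients. By \eqref{eq:Pstar}, the functions $K_i=\omega F_i^2$ are polynomials in $\mathbf y$, of degree $O(D)$. Put $q_i=K_i^m$ for $i\le3$, and let $q_4$ be the equation of $S$. The ideal $I=(q_1,\dots,q_4)$ has an isolated zero at $x_0\in\CC^4$.

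Write $q_i(\mathbf y)-q_i(\mathbf y')=\sum_jq_{ij}(\mathbf y,\mathbf y')(y_j-y_j')$. For $i\le3$, do this by decomposing $K_i(\mathbf y)-K_i(\mathbf y')$ and multiplying by $\sum_{r<m}K_i(\mathbf y)^rK_i(\mathbf y')^{m-1-r}$. As polynomials in $\mathbf y$, all minors of $(q_{ij})$ then lie in
\[
\mathcal P=\operatorname{span}\{K_1^{r_1}K_2^{r_2}K_3^{r_3}\,g(\mathbf y):0\le r_i<m,\ \deg g\le D_1\},
\]
for some $D_1=O(D)$.

Let $\res$ be the Grothendieck residue at $x_0$ with respect to $q_1,\dots,q_4$. It is a linear form on the local algebra $\mathcal O_{x_0}/I$. By the transformation law \cite[Chapter~5, \S1]{GH}, $\res\det(a_{ij})=1$ whenever $q_i=\sum_ja_{ij}(y_j-y_j(x_0))$. For a polynomial $g$ define
\[
W_g(\mathbf y)=\res_{\mathbf y'}\bigl(g(\mathbf y')\det q_{ij}(\mathbf y,\mathbf y')\bigr)\in\mathcal P .
\]
Then $W_1(x_0)=1$, and Cramer's rule gives
\begin{equation}\label{eq:Cramer}
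y_jW_g-W_{y_jg}\in\mathcal Pq_1+\dots+\mathcal Pq_4 .
\end{equation}
In particular $W_g\equiv gW_1\pmod I$, so the $W_g$ represent every class of $\mathcal O_{x_0}/I$. On $X$ we have $q_4=0$ and $\ord_1q_i\ge mD$. So the $W_g$ represent every holomorphic germ on $X$ modulo those with $\ord_1\ge mD$. This quotient has dimension at least $(mD)^3/6n^2$.

Next, $\ord_0y_j\ge-1$ and $\ord_0K_i\ge2T-1$. The right side of \eqref{eq:Cramer} thus has
\[
\ord_0\ge m(2T-1)-D_1\ge Z_0 .
\]
We have $\ord_0(t-t_0)=0$, and $W_{(t-t_0)^kg}=0$ for large $k$. Descending induction on $k$, using \eqref{eq:Cramer} for $y_1=t$, gives $\ord_0W_g\ge Z_0$.

It remains to move these functions into $V^M$. We have $tu=P_2-P_1^2\in V^2$, $h\in V^2$ and $tw\in V^3$, and
\[
u^*=\frac1{tu},\qquad w^*=-\frac{tu+tw}{(tu)^2},\qquad h^*=\frac{(tu+tw)^2}{4(tu)^2}+tu .
\]
So in either chart $\omega^{-1}\in V^2$, and both $t\omega^{-2}$ and $t\omega^{-2}y_j$ lie in $V^7$. Put $M=6m+7D_1$ and
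\[
G_g=(t\omega^{-2})^{D_1}\omega^{-3m}W_g\in V^M\otimes\CC .
\]
The multiplier has $\ord_0\ge0$, so $\ord_0G_g\ge Z_0$. Also $\omega^MG_g=t^{D_1}\omega^{3m+5D_1}W_g$, and the factor in front of $W_g$ has $\ord_1\le2M\le mD$. If all the forms of weight $<2mD$ vanish at $G_g$, then $\ord_1W_g\ge mD$. The bound for the rank follows.
\end{proof}

\subsection{The product formula}
Let $\mathcal Z$ be given by Lemma~\ref{lem:rows0} for $V^M$ and $Z_0$. Put
\[
N_0=|\mathcal Z|=O(m^3n^4),\qquad
N_1=\Bigl\lceil\frac{(mD)^3}{6n^2}\Bigr\rceil=\Bigl\lceil\frac{m^3n^4}{6Q^{18}}\Bigr\rceil .
\]
By Proposition~\ref{prop:interp}, we can add $N_1$ forms $\cL$ of weight $<Z_1$ to $\mathcal Z$ and keep linear independence. Evaluating all these forms on $N_0+N_1$ suitable monomials gives a square matrix with determinant $\Delta\in\mathbb K^\times$.

Let $d=[\mathbb K:\Q]$. For a place $\mathfrak v$ of $\mathbb K$ above $v$, let $|\cdot|_{\mathfrak v}$ extend $|\cdot|_v$. Then
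\begin{equation}\label{eq:product}
0=\sum_{\mathfrak v}\frac{[\mathbb K_{\mathfrak v}:\Q_v]}d\log|\Delta|_{\mathfrak v}.
\end{equation}
At each place, apply the row operations of Lemma~\ref{lem:rows0}. At the place given by $\mathbb K\subset\CC$, also replace each row $\cL$ by $\cL''$, as in Lemma~\ref{lem:rows1}(ii). Neither operation changes $\Delta$. Now take the factor $\cN_v(G)$ out of the column $G$, and bound each row by its largest entry.

By \eqref{eq:neutral}, the column factors, the rows from $\mathcal Z$, and the archimedean factor $(N_0+N_1)!$ together contribute at most
\[
O\bigl((N_0+N_1)mn^2\bigr)=O(m^4n^6)
\]
to \eqref{eq:product}. By Lemma~\ref{lem:rows1} and \eqref{eq:balance}, each of the other $N_1$ rows contributes at most
\[
O(mD\log n)-\frac{Z_0\log n}d=\Bigl(O(1)-\frac Qd\Bigr)mD\log n .
\]
The constant $O(1)$ does not depend on $Q$. Fix $Q$ so large that the last bracket is at most $-1$ and Lemma~\ref{lem:aux} holds. Then
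\[
\frac{m^4n^6\log n}{6Q^{24}}\le N_1mD\log n=O(m^4n^6).
\]
This fails for large $n$. Theorem~\ref{thm:main} is proved. \qed

\section{Eigenvalues and the H\"ormander--Bernhardsson constants}\label{sec:app}

Mathieu's equation is the system \eqref{eq:lin} on the divisor $u=0$.

\begin{proof}[Proof of Theorem~\ref{thm:Mathieu}]
The substitution $z=-\frac q4e^{2ix}$ turns \eqref{eq:Mathieu} into
\[
\Bigl(z\frac d{dz}\Bigr)^2y=\Bigl(\frac a4+z+\frac{q^2}{16z}\Bigr)y .
\]
This is \eqref{eq:lin} at the point $x_0=(q^2/16,\,a/4,\,0,\,0)\in U$, and $\gamma(x_0)=2\cos\pi\nu$. The point is algebraic and does not lie on $\mathcal E$. By Theorem~\ref{thm:main}, $\nu\notin\Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HB}]
Let $L_{a,b}f=\lambda f$ with $f\ne0$ entire. The function $y=z^{1/2}e^{a/2z}f(z)$ satisfies
\[
\Bigl(z\frac d{dz}\Bigr)^2y=\Bigl(\lambda+\frac14-b^2z^2+\frac{a^2}{4z^2}\Bigr)y .
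\]
Put $z=ce^{ix}$ with $c^2=ia/2b$. Then
\[
y''+\bigl(\lambda+\tfrac14-iab\cos2x\bigr)y=0,\qquad y(x+2\pi)=-y(x).
\]
The monodromy over the period $\pi$ therefore has eigenvalues $\pm i$, so $1/2$ is a characteristic exponent. If $ab\neq0$ is algebraic, Theorem~\ref{thm:Mathieu} shows that $\lambda$ is transcendental.

By \eqref{eq:HB}, the numbers $\pi/C$ and $L_\tau(1)/C$ are not both algebraic. Any two of the three nonzero ratios in the statement determine the third by multiplication or division. So at most one of them is algebraic.
\end{proof}

We end with the application to values of Painlev\'e transcendents.

\begin{corollary}\label{cor:sinh}
Let $v$ be a nonconstant solution of $v''+v'/r=\sinh v$ that is holomorphic at $r=0$. Suppose that $v$ is continued analytically to an algebraic point $r_0\ne0$. Then at least one of $e^{v(r_0)}$ and $v'(r_0)$ is transcendental.
\end{corollary}

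\begin{proof}
Put $t=(r/8)^4$ and $u=-64e^v/r^2$. Then $u$ solves \eqref{eq:PIII}, and $\kappa=-\frac14+rv'/8$. This integral curve is disjoint from $\mathcal E$, since $v$ is not constant. As $r\to0$, the matrix \eqref{eq:gauge} tends to one with a regular singularity at $z=0$ and exponents $\pm\frac14$. So $\gamma=0$ on the curve, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{remark}
Theorem~\ref{thm:HB} does not say which of the three ratios are transcendental. It also leaves open the irrationality of $C$ and of $L_\tau(1)$ themselves. Our argument needs every coordinate of $x_0$ to be algebraic, so it gives transcendence degree at least one and no more.
\end{remark}

\end{document}
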